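\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\kf}{{\mathbf k}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\Dc}{{\mathcal D}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Vc}{{\mathcal V}}
\newcommand{\hA}{\widehat{\Ac}}
\newcommand{\hD}{\widehat{\Dc}}
\newcommand{\hV}{\widehat{\Vc}}
\newcommand{\af}{{\mathfrak a}}
\newcommand{\cf}{{\mathfrak c}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\gf}{{\mathfrak g}}
\newcommand{\hf}{{\mathfrak h}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\lf}{{\mathfrak l}}
\newcommand{\mf}{{\mathfrak m}}
\newcommand{\pf}{{\mathfrak p}}
\newcommand{\qf}{{\mathfrak q}}
\newcommand{\rf}{{\mathfrak r}}
\newcommand{\sfr}{{\mathfrak s}}
\newcommand{\uf}{{\mathfrak u}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Lie}{Lie}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
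\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Lie's conjecture]{Lie's conjecture on transitive Lie algebras of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Lie's conjecture that every finite-dimensional transitive Lie algebra of vector fields can be written, in suitable coordinates, with coefficients that are polynomials in the coordinates and in exponentials of linear functions. We also show that no exponentials are needed if the Lie algebra is perfect, algebraic or primitive. The proof splits the action into differential operators and a commuting isotropy algebra, and removes the denominators by a substitution in a torus.
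\end{abstract}

\maketitle

\section{Introduction}

While listing the finite-dimensional Lie algebras of vector fields in a small number of complex variables, Sophus Lie noticed that the transitive ones could be written in a very simple form. Their coefficients were polynomials in the coordinates and in exponentials of linear functions. In 1893 he conjectured that this is so in any number of variables~\cite{LE}.

The conjecture can be stated algebraically. Let $\gf$ be a finite-dimensional Lie algebra over an algebraically closed field $\kf$ of characteristic zero, and let $\hf$ be a subalgebra of codimension $n$. By the work of Guillemin--Sternberg~\cite{GS} and Blattner~\cite{Bl}, there is a transitive action of $\gf$ by formal vector fields in $n$ variables with isotropy algebra $\hf$, and it is unique up to a change of coordinates. Lie's conjecture says that the coordinates can be chosen so that all coefficients belong to
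$$\Ec=\kf[x_1,\ldots,x_n]\big[\exp(\lambda x_i)\ \big|\ \lambda\in\kf,\ 1\le i\le n\big].$$

Jan Draisma~\cite{D1},~\cite{D2} brought the problem into this form and settled it for several classes of pairs. They include the pairs in which $\hf$ is joined to $\gf$ by a chain of subalgebras with steps of codimension one, and those in which $\hf$ has a complementary subalgebra acting nilpotently on $\gf$. Grabowska and Grabowski~\cite{GG} treated solvable Lie algebras by geometric methods. To our knowledge the conjecture has remained open in general, even for simple $\gf$.

The difficulty is easy to describe. Let $H\subset G$ be the corresponding groups. Any $n$-dimensional slice in $G$ transversal to $H$ gives coordinates on $G/H$, but the Jacobian of the slice appears in the denominators of the vector fields. In the cases above one can choose a slice with invertible Jacobian. For a general maximal reductive subalgebra of a simple Lie algebra no such choice is apparent.

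We obtain two results. The first is that Lie's conjecture holds for every pair $(\gf,\hf)$. The second is that exponentials are needed in at most
$$\dim \gf/([\gf,\gf]+\hf)$$
of the variables, and in none of them if $\gf$ is the Lie algebra of a linear algebraic group. In particular, every transitive action of a semisimple Lie algebra, and every finite-dimensional primitive Lie algebra of vector fields, is given by \emph{polynomial} vector fields in suitable coordinates. Both results are contained in Theorem~\ref{main}.

Our starting point is the isomorphism
$$\Ac\# U(\Vc)\cong \Dc\otimes U({\mathcal L}_+)$$
of Billig, Ingalls and Nasr~\cite{BIN} (see also~\cite{XL}). Here $\Ac$, $\Vc$ and $\Dc$ are the polynomial functions, vector fields and differential operators on an affine space, and ${\mathcal L}_+$ consists of the vector fields vanishing at the origin. It separates a transitive action into differential operators and a commuting copy of the isotropy algebra. We use such a separation for a pair $(\gf,\qf)$ and an arbitrary slice. It can be iterated along a chain of subalgebras, and it shows in which part of the isotropy algebra the poles occur.

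The new step concerns a semisimple Lie algebra. We do not try to make the Jacobian $F$ invertible. Instead we multiply the slice by $F^{2H}$, where $H$ is the grading element of a suitable parabolic subalgebra. Every term with denominator $F$ then acquires a factor $F^2$, and the vector fields become polynomial and tangent to the hypersurface $F=0$. This tangency allows us to remove the remaining poles, which come from the radical, by rescaling coordinates.

The parabolic subalgebra is supplied by the local structure theorem of Brion--Luna--Vust~\cite{BLV} and Knop~\cite{K}. The decay of the opposite nilradical along a torus, which we exploit, is familiar from the asymptotic theory of $G$-varieties in~\cite{K}. The rescalings are affine modifications in the sense of~\cite{KZ}.

Section 2 fixes the notation, and Section 3 establishes the splitting. In Section 4 we construct polynomial vector fields for a semisimple Lie algebra with an algebraic isotropy subalgebra. In Section 5 we pass to arbitrary pairs and prove the conjecture.

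\section{Definitions and Notations}

Throughout, $\kf$ is an algebraically closed field of characteristic zero, and $\gf$ is a finite-dimensional Lie algebra over $\kf$. We put
$$\Ac=\kf[x_1,\ldots,x_n],\qquad \hA=\kf[[x_1,\ldots,x_n]],\qquad \partial_i=\frac{\partial}{\partial x_i}.$$
We denote by $\Vc=\bigoplus_i\Ac\,\partial_i$ and $\hV=\bigoplus_i\hA\,\partial_i$ the Lie algebras of polynomial and formal vector fields, and by $\Dc$ and $\hD$ the corresponding algebras of differential operators. The number and the names of the variables will depend on the context.

Let $\qf\subset\gf$ be a subalgebra of codimension $n$. A \emph{realization} of $(\gf,\qf)$ is a homomorphism $\rho:\gf\to\hV$ such that $\rho(\xi)$ vanishes at the origin precisely when $\xi\in\qf$. Its \emph{coefficients} are the series $\rho(\xi)(x_i)$. Two realizations of the same pair differ by an automorphism of $\hA$~\cite{GS},~\cite{Bl}. Over $\mathbb C$, two convergent realizations differ by a convergent change of coordinates, since both describe the local homogeneous space of the pair.

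By Ado's theorem we may regard $\gf$ as a Lie algebra of matrices. A \emph{formal point} of $\gf$ is a finite product of matrices $e^a$, where $a\in\hA\otimes\gf$ and $a(0)=0$. Vector fields act on matrices entrywise. For $\zeta\in\hA\otimes\gf$ and $\eta\in\hV$ we have
\begin{equation}\label{exp}
e^{-a}\zeta e^{a}=e^{-\ad a}\zeta,\qquad
e^{-a}\eta(e^a)=\sum_{j\ge0}\frac{(-\ad a)^j}{(j+1)!}\,\eta(a).
\end{equation}
Hence, for every formal point $g$, the elements $g^{-1}\zeta g$ and $g^{-1}\eta(g)$ lie in $\hA\otimes\gf$ and do not depend on the matrix representation. If $f\in\hA$, $f(0)=1$ and $a\in\gf$, we write $f^a=\exp(a\log f)$, so that $f^{-a}\eta(f^a)=f^{-1}\eta(f)\,a$.

A \emph{slice} for $(\gf,\qf)$ is a formal point $g$ in $n$ variables such that the elements $\partial_i(g)(0)$ project to a basis of $\gf/\qf$.

Finally, we call $a\in\gf$ \emph{integral} if $\ad a$ is either nilpotent or diagonalizable with integer eigenvalues.

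\section{A splitting of the smash product}

This section is devoted to the following statement.

\begin{theorem}\label{split}
Let $g$ be a slice for $(\gf,\qf)$. For every $\xi\in\gf$ there is a unique $\rho(\xi)\in\hV$ such that
\begin{equation}\label{kappa}
\kappa(\xi)=g^{-1}\xi g+g^{-1}\rho(\xi)(g)
\end{equation}
lies in $\hA\otimes\qf$. The map $\rho$ is a realization of $(\gf,\qf)$. The map $\varphi=\rho+\kappa$, together with the identity on $\hA$, extends to an isomorphism of associative algebras
$$\hA\# U(\gf)\cong\hD\otimes U(\qf).$$
\end{theorem}

If one takes for $\gf$ the infinite-dimensional algebra $\Vc$ and for $g$ a translation, then (\ref{kappa}) gives the map of~\cite{BIN}. The underlying homomorphism of Lie algebras is an embedding of Kaloujnine--Krasner type, cf.~\cite{PRS}. We claim no novelty for Theorem~\ref{split}, but we need it for an arbitrary slice, so we prove it in three short lemmas.

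\begin{lemma}\label{exist}
The vector field $\rho(\xi)$ exists and is unique. It vanishes at the origin if and only if $\xi\in\qf$. The $\hA$-linear extension of $\varphi$ is a bijection from $\hA\otimes\gf$ to $\hV\oplus(\hA\otimes\qf)$.
\end{lemma}

\begin{proof}
Put $\omega_i=g^{-1}\partial_i(g)$. Since $\hA$ is local and $g$ is a slice,
$$\hA\otimes\gf=\hA\,\omega_1\oplus\cdots\oplus\hA\,\omega_n\oplus(\hA\otimes\qf).$$
So we can write $g^{-1}\xi g=-\sum_i f_i\omega_i+\kappa(\xi)$ in a unique way, and $\rho(\xi)=\sum_i f_i\partial_i$. At the origin we get $\xi\equiv-\sum_i f_i(0)\omega_i(0)$ modulo $\qf$, which gives the second claim. The third follows because conjugation by $g$ is an automorphism of $\hA\otimes\gf$.
\end{proof}

\begin{lemma}\label{hom}
The maps $\rho:\gf\to\hV$ and $\varphi:\gf\to\hV\ltimes(\hA\otimes\qf)$ are homomorphisms of Lie algebras.
\end{lemma}

\begin{proof}
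View $\hV\ltimes(\hA\otimes\gf)$ as a Lie algebra of matrix differential operators. Conjugation by $g$ is an automorphism
$$\Gamma(\eta+\zeta)=\eta+g^{-1}\eta(g)+g^{-1}\zeta g$$
of this Lie algebra. By definition, $\rho(\xi)$ is the only vector field for which $\Gamma(\rho(\xi)+\xi)$ belongs to the subalgebra $\hV\ltimes(\hA\otimes\qf)$, and this element is $\varphi(\xi)$. Constant matrices commute with vector fields, so
$$[\varphi(\xi),\varphi(\xi')]=\Gamma\big([\rho(\xi),\rho(\xi')]+[\xi,\xi']\big).$$
The left side lies in the subalgebra. By uniqueness $[\rho(\xi),\rho(\xi')]=\rho([\xi,\xi'])$, and then the right side is $\varphi([\xi,\xi'])$.
\end{proof}

\begin{lemma}\label{assoc}
The map $\varphi$ extends to an isomorphism $\hA\# U(\gf)\to\hD\otimes U(\qf)$.
\end{lemma}

\begin{proof}
The Lie algebra $\hV\ltimes(\hA\otimes\qf)$ lies in $\hD\otimes U(\qf)$, and $[\varphi(\xi),f]=\rho(\xi)(f)$ for $f\in\hA$. So $\varphi$ extends to a homomorphism. Filter the source by the degree in $U(\gf)$, and the target by the sum of the order in $\hD$ and the degree in $U(\qf)$. The associated graded map is the map of symmetric algebras over $\hA$ induced by the bijection of Lemma~\ref{exist}. Hence it is an isomorphism.
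\end{proof}

Theorem~\ref{split} follows from Lemmas~\ref{exist}--\ref{assoc}.

The isotropy part $\kappa$ is what allows us to pass to a smaller subalgebra without changing the coefficients already found.

\begin{proposition}\label{stack}
Let $g(x)$ be a slice for $(\gf,\qf)$, with maps $\rho$ and $\kappa$. Let $\qf'\subset\qf$ be a subalgebra of codimension $r$. Let $b(x,y)$ be a formal point of $\qf$, where $y=(y_1,\ldots,y_r)$, such that $b(x,0)=1$ and the elements $\frac{\partial b}{\partial y_j}(0)$ project to a basis of $\qf/\qf'$. Then $gb$ is a slice for $(\gf,\qf')$, and its maps are
\begin{equation}\label{stacked}
\rho'(\xi)=\rho(\xi)+\sum_{j=1}^r f_j\frac{\partial}{\partial y_j},\qquad
\kappa'(\xi)=b^{-1}\kappa(\xi)b+b^{-1}\rho'(\xi)(b),
\end{equation}
where the $f_j$ are determined by the condition $\kappa'(\xi)\in\kf[[x,y]]\otimes\qf'$.
\end{proposition}

\begin{proof}
The derivatives of $gb$ at the origin are those of $g$ in the variables $x$ and those of $b$ in the variables $y$. So $gb$ is a slice. For a vector field $\eta=\rho(\xi)+\sum_jf_j\frac{\partial}{\partial y_j}$ we have $\eta(g)=\rho(\xi)(g)$, and therefore
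$$(gb)^{-1}\xi\, gb+(gb)^{-1}\eta(gb)=b^{-1}\kappa(\xi)b+b^{-1}\eta(b).$$
This element lies in $\kf[[x,y]]\otimes\qf$. The elements $b^{-1}\frac{\partial b}{\partial y_j}$ project to a basis of $\kf[[x,y]]\otimes(\qf/\qf')$, so exactly one choice of the $f_j$ puts it in $\kf[[x,y]]\otimes\qf'$.
\end{proof}

\section{Semisimple Lie algebras of polynomial vector fields}

Let $\sfr$ be a semisimple Lie algebra and let $S$ be the simply connected group with $\Lie S=\sfr$. A subalgebra of $\sfr$ is \emph{algebraic} if it is the Lie algebra of a closed subgroup of $S$.

\begin{theorem}\label{ss}
Let $\kk\subset\sfr$ be an algebraic subalgebra. There exist a slice $g$ for $(\sfr,\kk)$ and a polynomial $J\in\Ac$ with $J(0)=1$ such that
\begin{enumerate}
\item $\rho(\xi)\in\Vc$ and $\kappa(\xi)\in\Ac\otimes\kk$ for all $\xi\in\sfr$;
\item $\rho(\xi)(J)\in J\Ac$ for all $\xi\in\sfr$;
\item in every finite-dimensional representation of $\sfr$, the matrix entries of $g^{-1}$ lie in $\Ac[J^{-1}]$.
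\end{enumerate}
\end{theorem}

We will use the local structure theorem in the following form. See \cite[\S2]{K} or \cite[\S4.2]{T}.

\begin{theorem}\label{lst}
Let $X$ be a smooth irreducible $S$-variety. There exist a parabolic subgroup $P\subset S$ with a Levi decomposition $P=P_uL$, and an $L$-stable locally closed subvariety $Z\subset X$, such that the action map $P_u\times Z\to X$ is an open embedding and $[L,L]$ acts trivially on $Z$.
\end{theorem}

For a parabolic subalgebra $\pf=\uf\oplus\lf$ with nilradical $\uf$ and Levi factor $\lf$, we denote the opposite nilradical by $\uf_-$. Thus $\sfr=\uf\oplus\lf\oplus\uf_-$.

\begin{lemma}\label{position}
There exist a parabolic subalgebra $\pf=\uf\oplus\lf$ and a subspace $\cf\subset\uf_-$ such that $\lf_0=\pf\cap\kk$ satisfies
$$[\lf,\lf]\subset\lf_0\subset\lf,\qquad [\lf_0,\cf]=0,\qquad \sfr=(\pf+\kk)\oplus\cf.$$
\end{lemma}

\begin{proof}
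Let $\kk=\Lie K$ and apply Theorem~\ref{lst} to $X=S/K$. Let $L_0$ be the kernel of the action of $L$ on $Z$. The torus $L/L_0$ acts faithfully on the irreducible variety $Z$, so some point $z\in Z$ has stabilizer $L_0$ in $L$. Since $P_u\times Z\to X$ is injective, the stabilizer of $z$ in $P$ is also $L_0$. After translating $P$, $L$ and $Z$ by an element of $S$, we may assume that $z$ is the base point of $S/K$. Then $\lf_0=\Lie L_0$, which gives the two inclusions.

The tangent space $T_zX=\sfr/\kk$ is the sum of $T_zZ$ and the image of $\uf$. The group $L_0$ fixes $Z$ pointwise, so $T_zZ\subset(\sfr/\kk)^{L_0}$. Being normal in $L$, the group $L_0$ is reductive. Hence $(\sfr/\kk)^{L_0}$ is the image of $\sfr^{L_0}$. The decomposition $\sfr=\pf\oplus\uf_-$ is $L_0$-stable, so
$$\sfr=\pf+\kk+\uf_-^{L_0}.$$
We take for $\cf$ a complement to $\pf+\kk$ that is contained in $\uf_-^{L_0}$.
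\end{proof}

Choose a Cartan subalgebra in $\lf$ and a system of simple roots for which $\pf$ is standard. The fundamental coweights of the simple roots outside $\lf$ form a basis of the centre of $\lf$. Let $H_1,\ldots,H_l$ be positive multiples of these coweights lying in the coroot lattice, and put $H=H_1+\cdots+H_l$. For every root $\alpha$ of $\uf$,
\begin{equation}\label{positive}
\alpha(H_j)\in{\mathbb Z}_{\ge0},\qquad \alpha(H)\ge1.
\end{equation}
Since $\lf_0\supset[\lf,\lf]$, we can number the $H_j$ so that $H_1,\ldots,H_m$ span a complement $\af$ to $\lf_0$ in $\lf$. Then
\begin{equation}\label{four}
\sfr=\uf\oplus\af\oplus\cf\oplus\kk.
\end{equation}

Fix bases $\{e_i\}$ of $\uf$ and $\{c_k\}$ of $\cf$. We use variables $x_i$, $z_j$, $y_k$ corresponding to $e_i$, $H_j$ $(j\le m)$, $c_k$, and we put $\Ac=\kf[x,z,y]$. Set
$$u=\exp\Big(\sum_i x_ie_i\Big),\qquad v=\exp\Big(\sum_k y_kc_k\Big),\qquad \gamma_k=\frac{\partial v}{\partial y_k}\,v^{-1}.$$
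The exponents are nilpotent. So $u$ and $v$ are polynomial in every finite-dimensional representation, and $\gamma_k\in\kf[y]\otimes\sfr$.

Using (\ref{four}), define a $\kf[y]$-linear endomorphism $\Theta$ of $\kf[y]\otimes\sfr$ by
$$\Theta|_{\uf\oplus\af}={\rm id},\qquad \Theta(c_k)=\gamma_k,\qquad \Theta(\nu)=v\nu v^{-1}\quad(\nu\in\kk).$$
At $y=0$ it is the identity, so $F=\det\Theta\in\kf[y]$ satisfies $F(0)=1$. We now define
$$t=F^{2H}\prod_{j=1}^m(1+z_j)^{H_j},\qquad g=u\,t\,v,\qquad J=F\prod_{j=1}^m(1+z_j).$$

\begin{lemma}\label{isslice}
The formal point $g$ is a slice for $(\sfr,\kk)$ and has property (3) of Theorem~\ref{ss}. Moreover, $t$ commutes with $\lf$, and
\begin{equation}\label{small}
t\,\uf\, t^{-1}\subset F^2\Ac\otimes\uf,\qquad t^{-1}\uf_-\,t\subset F^2\Ac\otimes\uf_-.
\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $g$ at the origin are $e_i$, $H_j$ and $c_k+2\frac{\partial F}{\partial y_k}(0)H$. Since $H\in\af+\kk$, they project to a basis of $\sfr/\kk$ by (\ref{four}).

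On a vector of weight $\mu$, the element $t$ acts by
$$t^\mu=F^{2\mu(H)}\prod_{j=1}^m(1+z_j)^{\mu(H_j)}.$$
All exponents are integers, which gives (3). If $\alpha$ is a root of $\lf$, then $t^\alpha=1$. If $\alpha$ is a root of $\uf$, then $t^\alpha\in F^2\Ac$ by (\ref{positive}), and this gives (\ref{small}).
\end{proof}

\begin{lemma}\label{regular}
The slice $g$ has properties (1) and (2) of Theorem~\ref{ss}.
\end{lemma}

\begin{proof}
Fix $\xi\in\sfr$. We construct a polynomial vector field $\eta$ and then check that $\eta=\rho(\xi)$. Write
$$u^{-1}\xi u=\zeta_++\zeta_0+\zeta_-$$
with components in $\Ac\otimes\uf$, $\Ac\otimes\lf$ and $\Ac\otimes\uf_-$. By (\ref{small}) the element $t^{-1}\zeta_-t$ is divisible by $F^2$. Since $F\Theta^{-1}$ has polynomial entries, we get
\begin{equation}\label{beta}
t^{-1}\zeta_-t=\beta_++\beta_0+\sum_k b_k\gamma_k+v\nu v^{-1},
\end{equation}
where $\beta_+\in F\Ac\otimes\uf$, $\beta_0\in F\Ac\otimes\af$, $b_k\in F\Ac$ and $\nu\in F\Ac\otimes\kk$.

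First, put $\eta(y_k)=-b_k$. As $F$ depends only on $y$, this gives
\begin{equation}\label{ypart}
\eta(F)\in F\Ac,\qquad \eta(v)v^{-1}=-\sum_kb_k\gamma_k.
\end{equation}

Next, use $\lf=\af\oplus\lf_0$ to write
$$\zeta_0+\beta_0+2\,\frac{\eta(F)}{F}\,H=\sum_{j=1}^m f_jH_j+\nu_0,\qquad f_j\in\Ac,\quad\nu_0\in\Ac\otimes\lf_0.$$
Put $\eta(z_j)=-(1+z_j)f_j$. Then $t^{-1}\eta(t)=2F^{-1}\eta(F)H-\sum_jf_jH_j$, so
\begin{equation}\label{zpart}
\zeta_0+\beta_0+t^{-1}\eta(t)=\nu_0.
\end{equation}

Finally, by (\ref{exp}) the elements $u^{-1}\frac{\partial u}{\partial x_i}$ are the images of the $e_i$ under a unipotent endomorphism of $\Ac\otimes\uf$. So they form a basis of this $\Ac$-module. By (\ref{small}) we have $t\beta_+t^{-1}\in\Ac\otimes\uf$. Hence we can choose $\eta(x_i)\in\Ac$ so that
\begin{equation}\label{xpart}
u^{-1}\eta(u)=-\zeta_+-t\beta_+t^{-1}.
\end{equation}

This defines $\eta\in\Vc$. Using (\ref{beta})--(\ref{xpart}), we compute
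\begin{align*}
v\big(g^{-1}\xi g+g^{-1}\eta(g)\big)v^{-1}
&=t^{-1}\big(u^{-1}\xi u+u^{-1}\eta(u)\big)t+t^{-1}\eta(t)+\eta(v)v^{-1}\\
&=\zeta_0+t^{-1}\zeta_-t-\beta_++t^{-1}\eta(t)-\sum_kb_k\gamma_k\\
&=\zeta_0+\beta_0+t^{-1}\eta(t)+v\nu v^{-1}\\
&=\nu_0+v\nu v^{-1}.
\end{align*}
Since $[\lf_0,\cf]=0$, the element $\nu_0$ commutes with $v$. Therefore
$$g^{-1}\xi g+g^{-1}\eta(g)=\nu_0+\nu\in\Ac\otimes\kk.$$
By the uniqueness in Theorem~\ref{split}, $\rho(\xi)=\eta$ and $\kappa(\xi)=\nu_0+\nu$. This proves (1). For (2), note that $J^{-1}\eta(J)=F^{-1}\eta(F)-\sum_jf_j\in\Ac$.
\end{proof}

Lemmas~\ref{isslice} and~\ref{regular} together prove Theorem~\ref{ss}. Restricting the isomorphism of Theorem~\ref{split} to $U(\sfr)$, we obtain an extension to all algebraic subalgebras of an embedding that is classical for parabolic ones (cf.~\cite{C}).

\begin{corollary}
Let $\kk$ be an algebraic subalgebra of codimension $n$ in a semisimple Lie algebra $\sfr$. Then $\varphi$ embeds $U(\sfr)$ into $\Dc\otimes U(\kk)$, where $\Dc$ is the Weyl algebra in $n$ variables.
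\end{corollary}

\begin{remark}
The role of the factor $F^{2H}$ can be seen in a small example. The vector fields
$$\partial_x,\qquad x\partial_x+\tau\partial_\tau,\qquad x^2\partial_x+2x\tau\partial_\tau+\tau\partial_w$$
span a copy of ${\mathfrak{sl}}_2$. The substitution $w=y^2$ creates a pole, since $\tau\partial_w=\frac{\tau}{2y}\partial_y$. The further substitution $\tau=y^2z$ removes it: $\tau\partial_\tau$ becomes $z\partial_z$, and $\tau\partial_w$ becomes $\frac12yz\partial_y-z^2\partial_z$. The price is that the action is no longer transitive along $y=0$.
\end{remark}

\section{Lie's conjecture}

We now consider an arbitrary finite-dimensional Lie algebra $\gf$ with a subalgebra $\hf$ of codimension $n$. Let $\rf$ be the solvable radical of $\gf$, and let $\rf_0$ be the span of the integral elements of $\gf$ that lie in $\rf$. Put
$$d=\dim\gf/([\gf,\gf]+\rf_0+\hf).$$

\begin{theorem}\label{main}
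The pair $(\gf,\hf)$ has a realization whose coefficients lie in
$$\kf[x_1,\ldots,x_n]\big[\exp(\lambda x_i)\ \big|\ \lambda\in\kf,\ 1\le i\le d\big].$$
In particular, Lie's conjecture holds.
\end{theorem}

We will descend from $\gf$ to $\hf$ along a chain of subalgebras. Fix a Levi decomposition $\gf=\sfr\ltimes\rf$. Let $\hf_0$ be the projection of $\hf$ to $\sfr$, and let $\kk$ be the smallest algebraic subalgebra of $\sfr$ containing $\hf_0$. Set
$$\ff=\kk\oplus\rf,\qquad \mf=[\gf,\rf]+[\ff,\rad\ff].$$
Then $\hf\subset\ff$ and $\rad\ff=\rad\kk\oplus\rf$.

\begin{lemma}\label{structure}
(a) The subspace $\mf$ is a nilpotent ideal of $\ff$.

(b) We have $[\ff,\ff]\subset\hf+\mf$.

(c) There are elements $a_1,\ldots,a_p\in\rad\ff$ projecting to a basis of $\ff/(\hf+\mf)$, of which at most $d$ are not integral.
\end{lemma}

\begin{proof}
(a) The commutator of a Lie algebra with its radical is a nilpotent ideal \cite[\S5.3]{Bou}. So $\mf$ is a sum of two nilpotent ideals of $\ff$.

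(b) By Chevalley's theorem \cite[Corollary 7.9]{Bor}, $[\kk,\kk]=[\hf_0,\hf_0]$. Since $\rf$ is central modulo $[\gf,\rf]$, the subspaces $[\ff,\ff]$, $[\kk,\kk]$, $[\hf_0,\hf_0]$ and $[\hf,\hf]$ all have the same image in $\gf/[\gf,\rf]$.

(c) We have $\ff=[\ff,\ff]+\rad\ff$, so $\rad\ff$ maps onto $\ff/(\hf+\mf)$. The subalgebra $\rad\kk$ is the Lie algebra of a connected solvable subgroup of $S$. Such a subgroup is a product of a torus and a unipotent group, and $S$ acts algebraically on $\gf$. Hence $\rad\kk$ is spanned by integral elements.

It is therefore enough to show that
$$\ff_1=\hf+\mf+\rad\kk+\rf_0$$
has codimension at most $d$ in $\ff$. By (b), $\ff_1$ contains $\kk=[\kk,\kk]+\rad\kk$. Since $\sfr+\ff=\gf$ and $\sfr\cap\ff=\kk$, it follows that $\ff/\ff_1\cong\gf/(\sfr+\ff_1)$. Finally, $\sfr+\ff_1$ contains $\hf$, $\rf_0$ and $[\gf,\gf]=\sfr+[\gf,\rf]$.
\end{proof}

The next definition records what is preserved during the descent. The vector fields must be regular, while the isotropy part may have poles, but only in $\mf$.

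\begin{definition}
Let $\qf\subset\ff$ be a subalgebra. Let $\Bc$ be an algebra with $\Ac\subset\Bc\subset\hA$, and let $J\in\Ac$ satisfy $J(0)=1$. A slice for $(\gf,\qf)$ is \emph{controlled} by $(\Bc,J)$ if for all $\xi\in\gf$:
\begin{enumerate}
\item[(C1)] the coefficients of $\rho(\xi)$ lie in $\Bc$;
\item[(C2)] $\rho(\xi)(J)\in J\Bc$;
\item[(C3)] $\kappa(\xi)\in\Bc\otimes\ff+\Bc[J^{-1}]\otimes\mf$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{start}
The pair $(\gf,\ff)$ has a slice controlled by $(\Ac,J)$ for some $J$.
\end{lemma}

\begin{proof}
Take $g$ and $J$ from Theorem~\ref{ss} for the pair $(\sfr,\kk)$. Since $\gf/\ff=\sfr/\kk$, the point $g$ is also a slice for $(\gf,\ff)$. For $\xi\in\sfr$ the elements $\rho(\xi)$ and $\kappa(\xi)$ are unchanged, so (C1)--(C3) hold.

For $\xi\in\rf$ we have $g^{-1}\xi g\in\hA\otimes\rf$. Hence $\rho(\xi)=0$ and $\kappa(\xi)=g^{-1}\xi g$. The difference $g^{-1}\xi g-\xi$ lies in $\hA\otimes[\gf,\rf]$. Its coefficients belong to $\Ac[J^{-1}]$ by Theorem~\ref{ss}(3), applied to the $\sfr$-module $\rf$. This gives (C3).
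\end{proof}

By Lemma~\ref{structure}(b), every subspace between $\hf+\mf$ and $\ff$ is a subalgebra. We pass through these one dimension at a time. This is the only step in which exponentials can appear, and it resembles the codimension one step in~\cite{D1}.

\begin{lemma}\label{abelian}
Let $\hf+\mf\subset\qf'\subset\qf\subset\ff$, where $\qf=\qf'\oplus\kf a$ and $a\in\rad\ff$. Suppose that $(\gf,\qf)$ has a slice controlled by $(\Bc,J)$. Then $(\gf,\qf')$ has a slice with one more variable $y$, controlled by some $(\Bc',J')$, where
$$\Bc'=\begin{cases}\Bc[y]&\text{if $a$ is integral,}\\ \Bc[y]\big[\exp(\lambda y)\ \big|\ \lambda\in\kf\big]&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
If $\ad a$ is diagonalizable with integer eigenvalues, put $w=\log(1+y)$ and $J'=(1+y)J$. In all other cases put $w=y$ and $J'=J$. The Jordan form of $\ad a$ shows that the entries of $e^{-w\ad a}$ always lie in $\Bc'[J'^{-1}]$.

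Apply Proposition~\ref{stack} with $b=e^{wa}$. Fix $\xi\in\gf$ and write $\kappa=\kappa(\xi)$, $\eta=\rho'(\xi)$. Formula (\ref{stacked}) becomes
$$\kappa'(\xi)=e^{-w\ad a}\kappa+\eta(w)\,a.$$
Since $[a,\ff]\subset\mf$, we have
$$e^{-w\ad a}\kappa-\kappa\in\Bc'[J'^{-1}]\otimes\mf.$$
Let $\ell$ be a linear function on $\ff$ with $\ell(\qf')=0$ and $\ell(a)=1$. It vanishes on $\mf$, so $f=\ell(\kappa)$ lies in $\Bc$ by (C3). The condition $\ell(\kappa'(\xi))=0$ gives $\eta(w)=-f$.

Thus $\eta(y)=-(1+y)f$ if $w=\log(1+y)$, and $\eta(y)=-f$ if $w=y$. In both cases (C1) and (C2) hold for $(\Bc',J')$. Condition (C3) holds because $\kappa'(\xi)\in\kappa-fa+\Bc'[J'^{-1}]\otimes\mf$.
\end{proof}

Let $\mf_1=\mf$ and $\mf_{j+1}=[\mf,\mf_j]$. These are ideals of $\ff$, and $\mf_j=0$ for large $j$. In the last part of the descent the poles of $\kappa$ would enter the vector fields, and we use (C2) to cancel them.

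\begin{lemma}\label{nilpotent}
Suppose that $(\gf,\hf+\mf_j)$ has a slice controlled by $(\Bc,J)$. Then $(\gf,\hf+\mf_{j+1})$ has a slice controlled by $(\Bc[y_1,\ldots,y_r],J)$, where $r=\dim(\hf+\mf_j)/(\hf+\mf_{j+1})$.
\end{lemma}

\begin{proof}
Put $\qf'=\hf+\mf_{j+1}$, and choose $v_1,\ldots,v_r\in\mf_j$ projecting to a basis of $(\hf+\mf_j)/\qf'$. Choose $M\ge0$ such that $J^M\kappa(\xi)\in\Bc\otimes\ff$ for all $\xi\in\gf$. Set
$$Y=\sum_{i=1}^ry_iv_i,\qquad Z=J^{-M}Y,$$
and apply Proposition~\ref{stack} with $b=e^Z$.

Fix $\xi$ and write $\kappa=\kappa(\xi)$, $\eta=\rho'(\xi)$. Since $J$ does not depend on $y$, we have $\eta(J)=\rho(\xi)(J)\in J\Bc$. So (C2) is preserved. By (\ref{exp}) and (\ref{stacked}),
$$\kappa'(\xi)\equiv\kappa-[Z,\kappa]+\eta(Z)\pmod{\kf[[x,y]]\otimes\mf_{j+1}}.$$
The left side lies in $\kf[[x,y]]\otimes\qf'$. Multiplying by $J^M$, we obtain
\begin{equation}\label{rescale}
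\sum_{i=1}^r\eta(y_i)\,v_i\equiv M\,\frac{\eta(J)}{J}\,Y+[Y,\kappa]-J^M\kappa\pmod{\kf[[x,y]]\otimes\qf'}.
\end{equation}
The first and third terms on the right have coefficients in $\Bc[y]$. For the second term, use (C3) to write $\kappa=\kappa^0+\kappa^1$ with $\kappa^0\in\Bc\otimes\ff$ and $\kappa^1\in\Bc[J^{-1}]\otimes\mf$. Then $[Y,\kappa^0]$ has coefficients in $\Bc[y]$, while $[Y,\kappa^1]$ takes values in $\mf_{j+1}\subset\qf'$ and drops out of (\ref{rescale}). Hence $\eta(y_i)\in\Bc[y]$, which is (C1).

It follows that both $Z$ and $\eta(Z)$ lie in $\Bc[y][J^{-1}]\otimes\mf$. Since $\mf$ is a nilpotent ideal of $\ff$, the series (\ref{exp}) for $b^{-1}\kappa b$ and $b^{-1}\eta(b)$ are finite. Therefore $\kappa'(\xi)-\kappa\in\Bc[y][J^{-1}]\otimes\mf$, which gives (C3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Start with the slice for $(\gf,\ff)$ given by Lemma~\ref{start}. Take $a_1,\ldots,a_p$ from Lemma~\ref{structure}(c), and apply Lemma~\ref{abelian} to the successive subalgebras
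$$\hf+\mf+\kf a_1+\cdots+\kf a_i,\qquad i=p,\,p-1,\,\ldots,\,0.$$
This produces a controlled slice for $(\gf,\hf+\mf)$. Its algebra $\Bc$ is generated by the variables and by exponentials in at most $d$ of them.

Now apply Lemma~\ref{nilpotent} for $j=1,2,\ldots$ until $\mf_{j+1}=0$. These steps add only polynomial variables, and they end with a controlled slice for $(\gf,\hf)$. By Theorem~\ref{split} its map $\rho$ is a realization of $(\gf,\hf)$. By (C1), after renumbering the variables, the coefficients lie in the required algebra.
\end{proof}

\begin{corollary}
The pair $(\gf,\hf)$ has a realization by polynomial vector fields in each of the following cases:
\begin{enumerate}
\item $[\gf,\gf]+\hf=\gf$, for example when $\gf$ is semisimple or perfect;
\item $\gf$ is the Lie algebra of a linear algebraic group and $\hf$ is any subalgebra;
\item $\hf$ is a maximal subalgebra of $\gf$.
\end{enumerate}
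\end{corollary}

\begin{proof}
In case (1) we have $d=0$. In case (2) the radical $\rf$ is the Lie algebra of a connected solvable group, so it is spanned by integral elements, and again $d=0$. In case (3), either (1) holds or $\hf\supset[\gf,\gf]$. In the latter situation $\hf$ is an ideal of codimension one, and $\gf\to\gf/\hf\cong\kf\,\partial_1$ is a polynomial realization.
\end{proof}

\begin{remark}
Exponentials cannot be avoided in general. Consider the transitive Lie algebra spanned by
$$\partial_1,\qquad\partial_2,\qquad e^{x_1}\partial_2,\qquad e^{\sqrt2\,x_1}\partial_2,$$
for which $d=1$. Suppose that it became polynomial in some coordinates. Then $f_1=e^{x_1}$ and $f_2=e^{\sqrt2\,x_1}$, as ratios of proportional polynomial vector fields, would be rational functions of the new coordinates. Since $df_1\wedge df_2=0$, they would be algebraically dependent, which they are not.
\end{remark}

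\begin{remark}
The proof uses that $\kf$ is algebraically closed, in particular to find the parabolic subalgebra and the torus in Section 4. We make no claim about the analogue for real Lie algebras.
\end{remark}

\end{document}
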